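\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\hol}{\operatorname{hol}}

\newtheorem*{prop*}{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{cor*}{Corollary}

\begin{document}

\title{On the Automorphism Groups of Compact Parabolic Geometries}
\author{Claude}
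\date{Autonomous unpublished manuscript}

\begin{abstract}
A group of automorphisms of a Cartan geometry of type $(G,P)$ determines
linear maps from its Lie algebra to $\fg$, and the curvature measures how
far these are from being homomorphisms. We use this relation to decide
which semisimple Lie groups without compact factors act on compact
parabolic geometries of a given type. They are exactly the ones whose Lie
algebra embeds into $\fg$. The embedding exists for every Cartan geometry
with semisimple $\fg$ on a compact manifold. Neither an invariant measure
nor a condition on the curvature is needed.

If the Lie algebra of such a group embeds into no proper parabolic
subalgebra of $\fg$, then the parabolic geometry is shown to be a quotient
of the universal covering of $G/P$. Finally, we prove the conjecture of
Bader, Frances, and Melnick that the nilpotence degree of a group of
automorphisms of a compact parabolic geometry is at most that of $P$.
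\end{abstract}
\maketitle

\section{Introduction}
Parabolic geometries are the Cartan geometries whose homogeneous model is
a generalized flag manifold $G/P$. They give a uniform description of
conformal, projective, almost quaternionic, and CR structures, among many
others. The automorphisms of such a geometry form a Lie group, which equals
$G$ for the homogeneous model. In the presence of curvature, its Lie algebra
need not be a subalgebra of $\fg$. It is a basic problem to find out which
groups can occur when the underlying manifold is compact.

For structures which determine a volume form, the case of simple groups is
governed by Zimmer's embedding theorem \cite{Z1}: A non--compact simple Lie
group which preserves a volume form and an algebraic reduction of the frame
bundle of a compact manifold is locally isomorphic to a subgroup of the
structure group. Parabolic geometries do not determine a volume form, and
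already on $G/P$ there is no invariant measure. In this situation Zimmer
obtained a bound on the real rank (\cite{Z2}). Conformal actions which attain
the bound were described by Bader and Nevo (\cite{BN}) and by Frances and
Zeghib (\cite{FZ}). Below the maximal rank, Pecastaing classified the
semisimple groups acting conformally on compact Lorentzian manifolds
(\cite{Pe1}). For groups of real rank one he found the smallest possible
index of the metric, and proved conformal flatness at that index for the
classical ones (\cite{Pe2}).

For general parabolic geometries, the strongest results known to us are due
to Bader, Frances, and Melnick (\cite{BFM}). They show that the real rank of
a connected group of automorphisms is at most that of $G$. In case of
equality its Lie algebra embeds into $\fg$, and a regular geometry is a
quotient of the universal covering of $G/P$. They also show that the
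nilpotence degree of the group exceeds that of $P$ by at most one, and they
conjecture that it never exceeds it, see \cite[1.2]{BFM}. For conformal
structures this was proved by Frances and Melnick (\cite{FM}).

Our starting point is the study of chains by \v Cap and \v Z\'adn\'\i k
(\cite{CZ}). They relate Cartan geometries of different types by means of a
linear map $\al$ between Lie algebras which is \textit{not} a homomorphism.
Applied to a flat geometry, their construction produces a geometry with
curvature
$$
\Psi_\al(X,Y)=[\al(X),\al(Y)]-\al([X,Y]).
$$
We read this formula in the opposite direction. A Lie algebra $\fs$ of
infinitesimal automorphisms determines a linear map $\al:\fs\to\fg$ at each
point of the Cartan bundle, and $\Psi_\al$ is the restriction of the
curvature $\ka$. Hence $\al$ \textit{is} a homomorphism for the modified
bracket $\be=[\ ,\ ]-\ka$.

The main step is to apply invariant theory to the pair $(\al,\be)$. Suppose
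that $\fs$ is semisimple without compact ideals and that the manifold is
compact. Then the invariant polynomials of the pair do not change if $\al$ is
composed with an inner automorphism of $\fs$. Hence the pair can be
degenerated to one which is equivariant for some homomorphism
$\rho:\fs\to\fg$. Working with $\al$ alone, one could end up with $\rho=0$.
It is the presence of $\be$ which forces $\rho$ to be injective. This proves
that $\fs$ embeds into $\fg$ (see Theorem \ref{3.3}), which completely
determines the semisimple groups without compact factors that act on compact
parabolic geometries of any given type.

The same argument controls the curvature. If $\fs$ embeds into no proper
parabolic subalgebra of $\fg$, then the geometry is flat, and it is a
quotient of the universal covering of $G/P$ (see Theorem \ref{4.2}). This
contains the semisimple case of the result on maximal rank from \cite{BFM},
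but it also applies to many groups of small rank. We make this explicit for
projective, Lagrangean contact, and CR structures, and for generic rank two
distributions in dimension five. In the last section we turn to nilpotent
groups. There we use that $\Psi_\al$ vanishes on the isotropy algebra to
prove the conjecture from \cite{BFM} (see Theorem \ref{5.3}).

\section{Cartan geometries, automorphisms, and curvature}\label{2}
In this section we fix our conventions and describe the curvature of a Cartan
geometry along the orbits of a group of automorphisms. All manifolds are
smooth, and the base of a Cartan geometry is assumed to be connected. We
refer to \cite{CS} for background.

\subsection{Cartan geometries}\label{2.1}
Let $G$ be a Lie group and $P\subset G$ a closed subgroup. A \textit{Cartan
geometry} of type $(G,P)$ on $M$ consists of a principal $P$--bundle
$\G\to M$ and a Cartan connection $\om\in\Omega^1(\G,\fg)$. We call the
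geometry compact if $M$ is compact. The curvature is the two--form
$K(\xi,\eta)=d\om(\xi,\eta)+[\om(\xi),\om(\eta)]$. At a point $u\in\G$ we
view it as the element $\ka_u\in\Lambda^2\fg^*\otimes\fg$ defined by
$$
\ka_u(A,B):=K(\om_u^{-1}(A),\om_u^{-1}(B)).
$$
The function $u\mapsto\ka_u$ is $P$--equivariant, and $\ka_u(A,B)=0$ for
$A\in\fp$. The principal bundle automorphisms which preserve $\om$ form a Lie
group $\Aut(\G,\om)$.

We speak of a \textit{parabolic geometry} if $\fg$ is semisimple and $\fp$ is
a proper parabolic subalgebra. In this case we assume as usual that $G$ has
finitely many components, that $\Ad$ has finite kernel, and that $G/P$ is
connected. Then $G/P$ is compact and $\Ad(P)$ has finite index in the
normalizer of $\fp$ in $\Aut(\fg)$. The nilradical $\fp_+$ of $\fp$ is the
orthogonal space of $\fp$ with respect to the Killing form. We will never
assume that the geometry is regular or normal.

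\subsection{The linear maps determined by automorphisms}\label{2.2}
Let $H\subset\Aut(\G,\om)$ be a connected Lie subgroup. For $X\in\fh$ we
denote by $X^\dagger$ the vector field on $\G$ whose flow is the action of
$\exp(tX)$. For $u\in\G$ we define
$$
\al_u:\fh\to\fg,\qquad \al_u(X):=\om(X^\dagger(u)).
$$
The following properties are well known, compare with \cite[section 2]{BFM}.

\begin{lemma*}
(1) The map $\al_u$ is injective.

\noindent
(2) For $h\in H$ and $g\in P$ we have
$\al_{h\cdot u\cdot g}=\Ad(g^{-1})\circ\al_u\circ\Ad(h^{-1})$.

\noindent
(3) For $X,Y\in\fh$ we have
$\ka_u(\al_u(X),\al_u(Y))=[\al_u(X),\al_u(Y)]-\al_u([X,Y])$.
\end{lemma*}
\begin{proof}
(1) The field $X^\dagger$ is $P$--invariant and commutes with all the fields
$\om^{-1}(A)$ for $A\in\fg$. Hence its zero set is open, closed, and
$P$--invariant. Since $M$ is connected, it is empty unless $X=0$.

\noindent
(2) This follows from $\exp(tX)h=h\exp(t\Ad(h^{-1})X)$, the invariance of
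$\om$ under $H$, and its equivariancy under $P$.

\noindent
(3) Since $X^\dagger$ preserves $\om$, we get
$X^\dagger\cdot\om(Y^\dagger)=\om([X^\dagger,Y^\dagger])$, and likewise with
$X$ and $Y$ exchanged. Thus
$d\om(X^\dagger,Y^\dagger)=\om([X^\dagger,Y^\dagger])$. For a left action
$[X^\dagger,Y^\dagger]=-[X,Y]^\dagger$, and the claim follows.
\end{proof}

Let $Q\subset H$ be the stabilizer of the base point of $u$, and define
$i:Q\to P$ by $q\cdot u=u\cdot i(q)$. Then
$\al_u\circ\Ad(q)=\Ad(i(q))\circ\al_u$, and $\al_u$ extends the derivative of
$i$. These are two of the three conditions for an extension pair $(i,\al_u)$
in \cite[3.1]{CZ}. The third one says that $\al_u$ induces an isomorphism
$\fh/\mathfrak q\to\fg/\fp$, so it holds exactly if the orbit is open. Part
(3) of the lemma shows that the formula for the curvature from \cite[3.3]{CZ}
remains true along arbitrary orbits.

\subsection{The modified bracket}\label{2.3}
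We put $\be_u:=[\ ,\ ]-\ka_u\in\Lambda^2\fg^*\otimes\fg$. This need not
satisfy the Jacobi identity, but part (3) of Lemma \ref{2.2} now reads as
\begin{equation*}
\be_u(\al_u(X),\al_u(Y))=\al_u([X,Y]).\tag{$*$}
\end{equation*}
We consider the pair $w_u:=(\al_u,\be_u)$ as a point of the vector space
$$
W:=\Hom(\fh,\fg)\oplus(\Lambda^2\fg^*\otimes\fg).
$$
The group $GL(\fg)$ acts naturally on $W$. This commutes with the action of
$H$ given by $h\cdot(\al,\be):=(\al\circ\Ad(h^{-1}),\be)$. Automorphisms
preserve the curvature, so for $h\in H$ and $g\in P$ we obtain
$$
w_{h\cdot u}=h\cdot w_u,\qquad w_{u\cdot g}=\Ad(g^{-1})\cdot w_u.
$$

\section{Semisimple groups of automorphisms}\label{3}
Throughout this section and the next one, $S$ is a connected semisimple Lie
group such that $\fs$ has no compact ideals. If $S\subset\Aut(\G,\om)$, we
use the notation of section \ref{2} with $H=S$.

\subsection{Invariant polynomials}\label{3.1}
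By a \textit{reductive subgroup} $L\subset GL(\fg)$ we mean the group of real
points of a possibly disconnected reductive algebraic group
$L_\C\subset GL(\fg\otimes\C)$ which is defined over $\R$. An
\textit{invariant} is a real polynomial on $W$ whose complex extension is
invariant under $L_\C$. The basic example is $L=\Aut(\fg)$ for semisimple
$\fg$, in which case $\fl\cong\fg$.

\begin{lemma*}
Let $(\G\to M,\om)$ be a compact Cartan geometry of type $(G,P)$, let
$S\subset\Aut(\G,\om)$, and let $L$ be a reductive subgroup which contains
$\Ad(P)$. Then $f(s\cdot w_u)=f(w_u)$ for all invariants $f$, all $s\in S$,
and all $u\in\G$.
\end{lemma*}
\begin{proof}
The invariants of degree at most $m$ form a finite dimensional representation
$I_m$ of $S$. By \ref{2.3}, the value $f(w_u)$ depends only on the base point
of $u$. Hence evaluation defines a continuous $S$--equivariant map
$M\to I_m^*$. Its image is compact, so it suffices to show that a vector with
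bounded $S$--orbit in a finite dimensional representation is fixed.

On the span of such an orbit, $S$ acts by a bounded set of operators. Each
simple ideal of $\fs$ is non--compact, so it contains an element $X\neq 0$
for which $\ad(X)$ is diagonalizable over $\R$. Then $X$ is diagonalizable
over $\R$ in every finite dimensional representation, and by boundedness it
acts trivially on the span. Since the kernel of a representation is an ideal,
all of $\fs$ acts trivially.
\end{proof}

\subsection{Degeneration to a closed orbit}\label{3.2}
We need two facts from invariant theory. First, two distinct closed
$L_\C$--orbits in $W\otimes\C$ are separated by an invariant, see
\cite[Chapter 1, \S2]{MFK}. Second, the Hilbert--Mumford criterion holds over
$\R$, see \cite{Birkes} and \cite[section 4]{Kempf}: For each $w\in W$ there
is a possibly trivial one parameter subgroup $\lambda:\C^*\to L_\C$ defined
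over $\R$ such that $w_0=\lim_{t\to 0}\lambda(t)\cdot w$ exists and
$L_\C\cdot w_0$ is closed. (For disconnected $L_\C$, apply this to the
identity component.) For tuples of elements of a Lie algebra, the passage
from $w$ to $w_0$ is the semisimplification studied in \cite{Rich}.

\begin{prop*}
Let $L\subset GL(\fg)$ be a reductive subgroup and let $w=(\al,\be)\in W$.
Suppose that $\al$ is injective, that $\be(\al(X),\al(Y))=\al([X,Y])$ for all
$X,Y\in\fs$, and that $f(s\cdot w)=f(w)$ for all invariants $f$ and all
$s\in S$.

Then there is an injective homomorphism $\rho:\fs\to\fl$, and an element
$A\in\fl$ which is diagonalizable over $\R$ and commutes with $\rho(\fs)$,
such that either $A\neq 0$ or $\rho(\fs)$ annihilates $\be$.
\end{prop*}
\begin{proof}
Choose $\lambda$ and $w_0=(\al_0,\be_0)$ as above, and let $A\in\fl$ be the
generator of $\lambda$. This is diagonalizable with integral eigenvalues. The
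existence of the limit means that $w$ is a sum of eigenvectors of $A$ with
non--negative eigenvalues, and $w_0$ is the component of eigenvalue zero. In
particular, $A\cdot w_0=0$.

Take $s\in S$. If $f$ is an invariant, then so is $f\circ s$, and invariants
are constant on the closures of orbits. Hence
$$
f(s\cdot w_0)=f(s\cdot w)=f(w)=f(w_0).
$$
The orbits $L_\C\cdot w_0$ and $L_\C\cdot(s\cdot w_0)=s\cdot(L_\C\cdot w_0)$
are both closed, so they coincide. Differentiating with respect to $s$ and
taking real parts, we get $\fs\cdot w_0\subset\fl\cdot w_0$. Thus the
stabilizer $\fk\subset\fs\oplus\fl$ of $w_0$ projects onto $\fs$.

Now $\fk$ contains $(0,A)$, so it splits into eigenspaces for the adjoint
action of this element. The eigenspaces with nonzero eigenvalue lie in
$0\oplus\fl$. Hence already the centralizer of $(0,A)$ in $\fk$ projects onto
$\fs$. By Levi's theorem this projection admits a splitting
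$X\mapsto(X,\rho(X))$. We obtain a homomorphism $\rho:\fs\to\fl$ whose image
commutes with $A$, and such that
$$
\rho(X)(\al_0(Y))=\al_0([X,Y]),\qquad \rho(X)\cdot\be_0=0
$$
for all $X,Y\in\fs$. If $A=0$, then $\be_0=\be$, so it only remains to prove
that $\rho$ is injective.

Suppose that $\ft\subset\ker(\rho)$ is a simple ideal. Since $\ft=[\ft,\ft]$,
the first of the two equations gives $\al_0(\ft)=0$. Let $F^j\subset\fg$ be
the sum of the eigenspaces of $A$ with eigenvalue at least $j$. The condition
on the eigenvalues occurring in $w$ says that
$$
\al(\fs)\subset F^0,\qquad \be(F^j,F^k)\subset F^{j+k},
$$
and $\al_0(\ft)=0$ says that $\al(\ft)\subset F^1$. Since $\al(\ft)\neq 0$,
there is a largest $j\geq 1$ with $\al(\ft)\subset F^j$. But then
$$
\al(\ft)=\al([\ft,\ft])\subset\be(F^j,F^j)\subset F^{2j},
$$
which is a contradiction.
\end{proof}

\subsection{The embedding theorem}\label{3.3}
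We can now prove our main result:

\begin{thm*}
Let $(\G\to M,\om)$ be a Cartan geometry of type $(G,P)$ on a compact
manifold, and let $S\subset\Aut(\G,\om)$ be a connected semisimple Lie
subgroup without compact factors. Then $\fs$ embeds into the Lie algebra of
any reductive subgroup $L\subset GL(\fg)$ which contains $\Ad(P)$.

In particular, if $\fg$ is semisimple, then $\fs$ is isomorphic to a
subalgebra of $\fg$.
\end{thm*}
\begin{proof}
Choose any $u\in\G$. By part (1) of Lemma \ref{2.2}, equation ($*$) from
\ref{2.3}, and Lemma \ref{3.1}, the pair $w_u$ satisfies the assumptions of
Proposition \ref{3.2}. For the last statement take $L=\Aut(\fg)$.
\end{proof}

\noindent
\textbf{Remark.} (1) Compactness was used only in \ref{3.1}. The proof there
shows that it suffices for the theorem that one $S$--orbit is relatively
compact in $M$.

\noindent
(2) Let $P\subset GL(n,\R)$ be a reductive algebraic group. A reduction of
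the frame bundle to $P$ together with a principal connection is a Cartan
geometry of type $(P\ltimes\R^n,P)$. Taking for $L$ the Zariski closure of
$\Ad(P)$, we get an embedding $\fs\to\fp$. So for these structures, Zimmer's
embedding exists without an invariant volume form.

\subsection{An example}\label{3.4}
Without an assumption on $\fg$, the last statement of Theorem \ref{3.3} is
wrong. This can be seen using an extension functor. Put $S=SL(2,\R)$ and let
$B\subset S$ be the group of upper triangular matrices with diagonal entries
$e^t$ and $e^{-t}$. Let $U$ be the one dimensional representation on which
such a matrix acts by $e^{-2t}$. Then $R:=B\ltimes U$ is the three
dimensional unimodular solvable group $Sol$, so it has a cocompact lattice
$\Gamma$.

Let $B$ act diagonally from the right on $\G:=S\times(\Gamma\backslash R)$.
The quotient $M$ fibers over the circle $S/B$ with fiber
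$\Gamma\backslash R$, so it is compact. The Maurer--Cartan form defines an
$S$--invariant flat Cartan connection on $\G\to M$ with values in
$\fs\oplus\fb\oplus U$. Now put $G:=B\ltimes(\fs\oplus U)$, where
$\fs\oplus U$ is viewed as an abelian group. The map
$$
\fs\oplus\fb\oplus U\to\fg=\fb\ltimes(\fs\oplus U),\qquad
(X,Y,c)\mapsto (Y;X-Y,c)
$$
is an isomorphism of $B$--modules which sends $(Y,Y,0)$ to $Y\in\fb$.
Composing with it, we obtain an $S$--invariant Cartan geometry of type
$(G,B)$ on $M$, as in \cite[3.1]{CZ}. Since $\fg$ is solvable, it does not
contain $\fs$.

\section{Applications}\label{4}
For parabolic geometries the homogeneous model is itself compact, so Theorem
\ref{3.3} becomes a classification. We then show that the geometry is
essentially unique if $\fs$ does not fit into a proper parabolic subalgebra,
and discuss some specific structures.

\subsection{The possible groups}\label{4.1}
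Any subalgebra of $\fg$ is the Lie algebra of a connected Lie subgroup of
$G$, which acts on the homogeneous model $G\to G/P$. Together with Theorem
\ref{3.3} this gives:

\begin{cor*}
Let $(G,P)$ be the type of a parabolic geometry, and let $\fs$ be a
semisimple Lie algebra without compact ideals. Then $\fs$ is the Lie algebra
of a group of automorphisms of some compact geometry of type $(G,P)$ if and
only if it is isomorphic to a subalgebra of $\fg$.
\end{cor*}

In particular, the answer is independent of $P$. It does not change if one
admits only regular normal geometries, or only flat ones.

\subsection{Flatness and completeness}\label{4.2}
We will use the following result of Borel and Tits (\cite{BT}). Let $\fg$ be
semisimple and let $\mathfrak u\subset\fg$ be a nonzero subalgebra consisting
of nilpotent elements. Then there is a proper parabolic subalgebra which
contains the normalizer of $\mathfrak u$, and whose nilradical contains
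$\mathfrak u$. We also recall that for a nonzero $A\in\fg$ with $\ad(A)$
diagonalizable over $\R$, the eigenspaces with non--negative eigenvalue add
up to a proper parabolic subalgebra. This contains the centralizer of $A$.

\begin{thm*}
Let $(\G\to M,\om)$ be a compact parabolic geometry of type $(G,P)$, and let
$S\subset\Aut(\G,\om)$ be a connected semisimple Lie subgroup without compact
factors. Suppose that no proper parabolic subalgebra of $\fg$ contains a
subalgebra isomorphic to $\fs$. Then the geometry is flat, and it is
isomorphic to a quotient of the universal covering of $G/P$ by a discrete
group of automorphisms.
\end{thm*}
\begin{proof}
Fix $u\in\G$, and apply Proposition \ref{3.2} to $w_u$ with $L=\Aut(\fg)$. We
obtain an injective homomorphism $\rho:\fs\to\fg$, and an element $A$
commuting with its image. By assumption $\rho(\fs)$ lies in no proper
parabolic subalgebra, so $A=0$. Hence $\rho(\fs)$ annihilates $\be_u$. It also
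annihilates the Lie bracket of $\fg$, and thus it annihilates $\ka_u$.

Let $E\subset\fg^*$ be the span of the functionals
$B\mapsto\phi(\ka_u(B,C))$ for $C\in\fg$ and $\phi\in\fg^*$. Then $E$ is
invariant under $\rho(\fs)$, and its elements vanish on $\fp$. The Killing
form therefore identifies $E$ with a $\rho(\fs)$--invariant subspace of
$\fp_+$. The subalgebra generated by this subspace consists of nilpotent
elements and is normalized by $\rho(\fs)$. By the result of Borel and Tits it
must be zero. Hence $\ka_u=0$, and since $u$ was arbitrary, the geometry is
flat.

A flat geometry is locally isomorphic to the homogeneous model, and the
transition maps are locally left multiplications by elements of $G$, see
\cite[1.5.2]{CS}. Let $\tilde\G$ be the pull--back of $\G$ to the universal
covering $\tilde M$. Then we get a $P$--equivariant developing map
$D:\tilde\G\to G$, which pulls back the Maurer--Cartan form to $\om$, and a
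homomorphism $\hol:\pi_1(M)\to G$ such that
$D(\gamma\cdot u)=\hol(\gamma)D(u)$. Under $D$, the lift of $X^\dagger$
corresponds to a right invariant vector field on $G$. This means that
$\varphi:=\Ad(D(u))\circ\al_u$ is independent of $u\in\tilde\G$. By Lemma
\ref{2.2}, $\varphi:\fs\to\fg$ is an injective homomorphism. Since
$\al_{\gamma\cdot u}=\al_u$, we get $\Ad(\hol(\gamma))\circ\varphi=\varphi$
for all $\gamma\in\pi_1(M)$.

The centralizer of the semisimple subalgebra $\varphi(\fs)$ in $\Aut(\fg)$ is
a reductive algebraic group. It contains no nontrivial $\R$--split torus,
since otherwise $\varphi(\fs)$ would lie in a proper parabolic subalgebra.
Hence it is compact, and $\hol$ has values in a compact subgroup of $G$.
Choose a Riemannian metric on $G/P$ which is invariant under this subgroup.
Its pull--back to $\tilde M$ descends to $M$, so it is complete. Therefore
the map $\tilde M\to G/P$ induced by $D$ is a covering, which completes the
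proof.
\end{proof}

\noindent
\textbf{Remark.} A semisimple subalgebra of a proper parabolic subalgebra has
smaller real rank than $\fg$. So the theorem applies whenever $\fs$ and $\fg$
have the same real rank. This is the semisimple case of
\cite[Theorem 1.5]{BFM}, where the geometry is assumed to be regular.

\subsection{Some specific structures}\label{4.3}
The structures below are equivalent to regular normal parabolic geometries,
and their automorphisms are those of the Cartan geometry, see
\cite[Chapter 4]{CS}. We call a structure \textit{standard} if it satisfies
the conclusion of Theorem \ref{4.2}. For simple $\fs$, we denote by $m_\R$ and
$m_\C$ the minimal dimensions of nontrivial representations of $\fs$ on real
and on complex vector spaces.

\begin{cor*}
Let $S$ be a connected non--compact simple Lie group which acts nontrivially
on a compact manifold $M$.

\noindent
(1) Suppose that $S$ preserves a Lagrangean contact structure with
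$\dim(M)=2n+1$, or a projective structure with $\dim(M)=n+1\geq 2$. Then
$n+2\geq m_\R$, and in case of equality the structure is standard.

\noindent
(2) Suppose that $S$ preserves a non--degenerate partially integrable almost
CR structure of hypersurface type and signature $(p,q)$. Then $\fs$ embeds
into $\mathfrak{su}(p+1,q+1)$. If $p+q+2=m_\C$, then the structure is
standard, so in particular it is integrable and spherical.

\noindent
(3) Suppose that $\dim(M)=5$ and that $S$ preserves a distribution with
growth vector $(2,3,5)$. Then either $\fs\cong\mathfrak{sl}(2,\R)$ or the
distribution is standard. In the latter case $M$ is covered by
$S^2\times S^3$.
\end{cor*}
\begin{proof}
In (1) and (2), the algebra $\fg$ is $\mathfrak{sl}(n+2,\R)$ and
$\mathfrak{su}(p+1,q+1)$, respectively, so Theorem \ref{3.3} gives the first
claims. Proper parabolic subalgebras act reducibly on the standard
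representation, whereas a nontrivial representation of $\fs$ of minimal
dimension is irreducible. Thus Theorem \ref{4.2} applies in case of equality.
In (3), $\fg$ is the split form of $G_2$, and the semisimple part of a proper
parabolic subalgebra is either zero or $\mathfrak{sl}(2,\R)$.
\end{proof}

For example, the split form of $E_8$ preserves a projective structure on a
compact manifold only from dimension $247$ on, and in that dimension the
manifold is a quotient of the sphere. Part (2) applies to $Sp(a,b)$ in
signature $(2a-1,2b-1)$, where the real rank of $\fs$ is half of that of
$\fg$. Part (3) applies to the rank one group $SU(1,2)$.

\section{Nilpotent groups of automorphisms}\label{5}
For a Lie algebra $\fh$ we put $\fh^1:=\fh$ and $\fh^{j+1}:=[\fh,\fh^j]$. If
$\fh$ is nilpotent, its \textit{degree} is the largest $j$ with
$\fh^j\neq 0$. Following \cite{BFM}, we denote by $n(R)$ the maximal degree of
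a connected nilpotent subgroup of a Lie group $R$.

\subsection{}\label{5.1}
We start with a special case of \cite[Theorem 4.1]{BFM}, for which we include
a direct proof.

\begin{lemma*}
Let $(\G\to M,\om)$ be a compact parabolic geometry of type $(G,P)$, and let
$H\subset\Aut(\G,\om)$ be a connected nilpotent Lie subgroup. Then there is a
point $u\in\G$ and a subalgebra $\check\fh\subset\fp$ consisting of nilpotent
elements of $\fg$, such that $[\check\fh,\al_u(\fh)]\subset\al_u(\fh)$ and
$$
B\mapsto\al_u^{-1}\circ\ad(B)\circ\al_u
$$
defines a surjective homomorphism $\check\fh\to\ad(\fh)$.
\end{lemma*}
\begin{proof}
The group $\bar H:=\Ad(H)\subset GL(\fh)$ is unipotent and algebraic. Thus
$\bar H\times\Ad(P)$ has finite index in a real algebraic group. Its orbits
in $\Hom(\fh,\fg)$ are locally closed and homeomorphic to the corresponding
homogeneous spaces, and its stabilizers have finitely many components, see
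\cite[3.1]{Z3}.

Let $M_0\subset M$ be a minimal non--empty closed $H$--invariant subset. By
part (2) of Lemma \ref{2.2} and minimality, the orbits of the maps $\al_u$
with $u$ over $M_0$ all have the same closure. Being locally closed, they are
all equal to a single orbit $\mathcal O$. Fix such a point $u$, and let
$\bar H_1\subset\bar H$ be the projection of the stabilizer of $\al_u$. This
subgroup has finitely many components, so it is closed and connected, and
$\bar H/\bar H_1$ is diffeomorphic to a vector space. But we have a continuous
equivariant, and hence surjective, map
$M_0\to\mathcal O/\Ad(P)=\bar H/\bar H_1$. Therefore $\bar H_1=\bar H$.

Consequently, the algebraic subalgebra
$\{B\in\fp:\ad(B)\circ\al_u\in\al_u\circ\ad(\fh)\}$ maps onto $\ad(\fh)$.
Since $\bar H$ is unipotent, a reductive Levi factor is mapped to zero. So we
may take for $\check\fh$ the Lie algebra of the unipotent radical.
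\end{proof}

\subsection{An algebraic lemma}\label{5.2}
Let $\mathfrak m\oplus\mathfrak a\oplus\fn$ be a minimal parabolic subalgebra
of a non--compact semisimple Lie algebra $\fg$, and denote the restricted
root spaces by $\fg_\gamma$. We use the standard facts on these from
\cite[Chapters VI and VII]{Knapp}. The degree $d$ of $\fn$ equals the maximal
height of a restricted root, and it does not depend on any choices.

\begin{lemma*}
Let $\check\fh\subset\fn$ be a subalgebra, let $E\in\check\fh^d$, and let
$C\in\fg$. If $[E,C]$ commutes both with $C$ and with $\check\fh$, then
$[E,C]=0$.
\end{lemma*}
\begin{proof}
Projecting to the simple ideals, we may assume that $\fg$ is simple and that
$E\neq 0$. Then the highest restricted root $\theta$ has height $d$, and
$E\in\fg_\theta$. Only the components of height one contribute to a bracket
of $d$ elements of $\fn$, and $\theta$ involves every simple root. Hence for
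each simple root $\sigma$, the projection $\check\fh\to\fg_\sigma$ is nonzero.
So we can choose $e\in\check\fh$ whose components $e_\sigma\in\fg_\sigma$ are
nonzero for all simple roots $\sigma$.

We claim that if $E'$ is the image of $E$ under an inner automorphism and
$[e,E']=0$, then $E'\in\fg_\theta$. The minimal parabolic subgroup preserves
$\fg_\theta$. By the Bruhat decomposition, we thus have $E'=\Ad(\nu)(E'')$
with $\nu\in\exp(\fn)$ and $0\neq E''\in\fg_\gamma$, where $\gamma$ lies in
the orbit of $\theta$ under the Weyl group. The element $\Ad(\nu^{-1})(e)$
commutes with $E''$ and has the same components $e_\sigma$ as $e$. Looking at
the component in $\fg_{\gamma+\sigma}$, we get $[e_\sigma,E'']=0$ for all
simple roots $\sigma$. Now $e_\sigma$ is part of an
$\mathfrak{sl}(2,\R)$--triple whose semisimple element is the coroot of
$\sigma$. Hence $\ad(e_\sigma)$ is injective on $\fg_\gamma$ whenever
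$\langle\gamma,\sigma\rangle<0$. It follows that $\gamma$ is dominant, so
$\gamma=\theta$. Since $\exp(\fn)$ acts trivially on $\fg_\theta$, the claim
follows.

Put $F:=[E,C]$. Since $[F,C]=0$, we have $\exp(-\ad(C))(E)=E+F$. Both $E$ and
$F$ commute with $e$, so the claim shows that $F\in\fg_\theta$. Let $C_0$ be
the component of $C$ in $\mathfrak m\oplus\mathfrak a$. Comparing components
in $\fg_\theta$, we get $[E,C_0]=F$ and $[F,C_0]=0$. Thus
$\ad(C_0)^2(E)=0$. But $\ad(C_0)$ is semisimple, so $F=-\ad(C_0)(E)=0$.
\end{proof}

\subsection{The bound on the degree}\label{5.3}
Combining the two lemmas with the formula for the curvature, we obtain the
bound conjectured in \cite{BFM}.

\begin{thm*}
Let $(\G\to M,\om)$ be a compact parabolic geometry of type $(G,P)$. Then
every connected nilpotent Lie subgroup of $\Aut(\G,\om)$ has degree at most
$d$, the maximal height of a restricted root of $\fg$. In particular,
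$$
n(\Aut(\G,\om))\leq n(P).
$$
\end{thm*}
\begin{proof}
Let $H$ be such a subgroup, choose $u$ and $\check\fh$ as in Lemma \ref{5.1},
and write $\al=\al_u$. The subalgebra $\check\fh+\fp_+$ consists of nilpotent
elements, so it lies in the nilradical $\fn$ of some minimal parabolic
subalgebra. In particular $\check\fh^{d+1}=0$. Since $\check\fh$ maps onto
$\ad(\fh)$, we see that $\fh^{d+1}$ is central in $\fh$.

Take $X\in\fh^d$ and $Y\in\fh$, and put $Z:=[X,Y]$. We have to prove that
$Z=0$. Choose $E\in\check\fh^d$ which is mapped to $\ad(X)$, and put
$C:=\al(Y)$. Then $[E,C]=\al(Z)$. Since $Z$ is central, this element commutes
with $\check\fh$.

Now $E$ is central in $\fn$, so it commutes with $\fp_+$. By invariance of the
Killing form, $[E,\fg]$ is orthogonal to $\fp_+$, and hence contained in
$\fp$. Thus $\al(Z)\in\fp$, and the curvature vanishes upon insertion of
$\al(Z)$. Part (3) of Lemma \ref{2.2} gives
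$$
[\al(Z),C]=\al([Z,Y])+\ka_u(\al(Z),\al(Y))=0.
$$
Therefore Lemma \ref{5.2} applies and shows that $\al(Z)=0$. Since $\al$ is
injective, $Z=0$. The last statement follows because $\fp$ contains the
nilradical of a minimal parabolic subalgebra, whence $d\leq n(P)$.
\end{proof}

The bound is attained on the homogeneous model, so it is sharp for every type
$(G,P)$. For conformal structures of indefinite signature, the manifolds on
which it is attained are also described in \cite{FM}. We do not address this
question for other types.

\end{document}
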